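\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Frac}{\operatorname{Frac}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\perf}{\mathrm{perf}}

\title{Embedding problems over fields that are not large}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
D\`ebes and Deschamps conjectured that every finite split embedding problem over a field has a regular solution.
Pop proved this for large fields, and Bary-Soroker and Fehm asked whether it holds for any other field.

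We show that it does, in every characteristic.
Our fields are weakly large but have no large finite extension, which answers a second question of the same authors.
We solve embedding problems in a Laurent series field, retain only a small subfield, and rule out largeness by Anscombe's theorem on existentially generated subfields.
We also give examples algebraic over $\mathbb{F}_p(t)$, and an example in characteristic zero over which the Mordell--Weil theorem holds.
\end{abstract}
\maketitle

Following Pop \cite{Pop}, a field $K$ is called {\bf large} (or {\em ample}) if, for each smooth curve $X$ over $K$, the set $X(K)$ is empty or infinite.
It is {\bf weakly large} if each curve over $K$ has infinitely many points in some finite extension of $K$, which may depend on the curve.
We say that $K$ has the {\bf D\`ebes--Deschamps property} if every finite split embedding problem over $K$ has a regular solution; see Section~\ref{sec:embedding} for the terminology.
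It is conjectured in \cite{DD} that all fields have this property.
The conjecture contains the regular inverse Galois problem, and Pop proved it for large fields.

Bary-Soroker and Fehm report in \cite{BF} that every field for which the conjecture had been proved turned out to be large, and that this led to speculation that it holds only for large fields.
Their Question VI asks whether it holds for some field that is not large.
Their Question IV asks, in part, whether every weakly large field has a large finite extension.
The following theorem settles both.

\begin{theorem}\label{thm:main}
Every countable field $k$ has a countable regular extension $K$ such that
\begin{enumerate}
\item $K$ has the D\`ebes--Deschamps property,
\item $K$ is weakly large, and
\item no finite extension of $K$ is large.
\end{enumerate}
\end{theorem}

In positive characteristic there are examples which need no tower of transcendental extensions, and for which more is true.

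\begin{theorem}\label{thm:algebraic}
For each prime $p$ there is a separable algebraic extension $K$ of $\mathbb{F}_p(t)$ which satisfies {\rm(1)--(3)}, and such that every finite split embedding problem over $K(x)$ has a regular solution.
If $p$ is odd, one may take for $K$ the compositum of all finite separable extensions of $\overline{\mathbb{F}}_p(t)$ whose ramification indices are all at most $2$.
\end{theorem}

In characteristic zero, the D\`ebes--Deschamps property is even compatible with the basic finiteness theorems for number fields.

\begin{theorem}\label{thm:MW}
\leavevmode
\begin{enumerate}
\item[(a)] Let $K$ be a field of characteristic zero over which every variety with trivial Albanese has a rational point.
Then $K$ has the D\`ebes--Deschamps property.
\item[(b)] There is a field $K$ of characteristic zero with the D\`ebes--Deschamps property such that, over each finite extension of $K$, every abelian variety has a finitely generated group of rational points, and every smooth projective curve of genus at least $2$ has finitely many rational points.
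\end{enumerate}
\end{theorem}

The closest earlier results concern the regular inverse Galois problem, which is the case of embedding problems with trivial quotient.
Koenigsmann \cite{Ko} solved it over a field that is not large, and Ye \cite{Ye} has recently treated it over fields avoiding a curve.
Theorem~\ref{thm:MW}(a) applies in particular to the curve-excluding fields of Johnson and Ye \cite{JY}.
The other part of Question IV was answered by Srinivasan \cite{Sr}, who found a field that is not large but has a large finite extension.
Towers of function fields that add no points to a given curve, and the use of Weil restriction in them, are familiar from \cite{Sr} and \cite{JY}.
A precedent for Theorem~\ref{thm:algebraic} is Hrushovski's construction of a field that is not PAC although its perfect hull is; see \cite[Section 11.7]{FJ}.
We do not obtain an example that is algebraic over $\mathbb{Q}$.

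We use the main theorem of Anscombe's paper \cite{A}.
There, a passage to the henselian field $K((s))$ shows that a subfield of a large field generated by an infinite existentially definable set contains all $p^n$-th powers, for some $n$.
In our construction, we solve an embedding problem in a Laurent series field, keep only a subfield generated by the solution, and arrange that adjoining this subfield does not enlarge certain existentially definable sets.
Anscombe's theorem then shows that the resulting field is not large.
Her theorem, over an imperfect field, must allow for a power of Frobenius.
Such a power also appears in the proof of Theorem~\ref{thm:algebraic}: a curve over our field need not behave as it would over a large field, but a high enough Frobenius twist of it does.

Section~\ref{sec:embedding} recalls what we need about embedding problems, and Section~\ref{sec:small} constructs extensions which add no points to suitable curves.
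Sections~\ref{sec:projective} and~\ref{sec:ramification} concern `{\em projectively large} fields' and fields of bounded ramification.
In Section~\ref{sec:Hurwitz} we study Hurwitz spaces, using a theorem of Landesman and Levy; this is needed only for Theorem~\ref{thm:MW}.
The three theorems are proved in Section~\ref{sec:proofs}.

\subsection*{Notation}

We write $\overline{K}$ for an algebraic closure of $K$, and $K^{\perf}$ for its perfect hull.
The letter $x$ denotes an indeterminate.
A {\bf variety} is a geometrically integral separated scheme of finite type over a field, and a {\bf curve} is a variety of dimension one.
For a curve $X$ over $K$, we let $g(X)$ be the genus of the smooth projective model of $X_{\overline{K}}$.
A variety $V$ over $K$ has {\bf trivial Albanese} if every rational map from $V_{\overline{K}}$ to an abelian variety is constant.

If $F/K$ is regular and $M/K$ is algebraic, then $M\otimes_K F$ is a field, which is regular over $M$.
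We denote it by $MF$.

\section{Embedding problems}\label{sec:embedding}

\begin{definition}
A {\bf finite split embedding problem} over a field $E$ is a pair $(L/E,A)$, where $L/E$ is a finite Galois extension and $A$ is a finite group with an action of $Q=\Gal(L/E)$.
A {\bf solution} is a Galois extension $N/E$ containing $L$, together with an isomorphism $\Gal(N/E)\to A\rtimes Q$ under which restriction to $L$ becomes the projection to $Q$.
When $E=K(x)$, the solution is {\bf regular} if $K$ has the same relative algebraic closure in $N$ as in $L$.
\end{definition}

Let $(L/K,A)$ be a finite split embedding problem over $K$, and let $F/K$ be a regular extension, possibly $F=K$.
By a {\bf regular solution over $F$} we mean a regular solution $N$ of the problem $(LF(x)/F(x),A)$.
The field $N$ is then a regular extension of $LF$.

Two elementary properties will be used.
First, a regular solution $N$ over $F$ gives the regular solution $\Frac(N\otimes_F F')$ over any regular extension $F'$ of $F$.
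Second, a regular solution over $F$ is defined over a subfield of $F$ that is finitely generated over $K$.
Indeed, it is described by the minimal polynomial of a primitive element and by the expressions for the conjugates of that element and for a generator of $L$.
These involve finitely many coefficients.

The first part of the next statement is due to Pop \cite{Pop}.
Both parts are contained in the results of Harbater and Stevenson.

\begin{fact}[{\cite[Section 4]{HS}}]\label{fact:Pop}
Let $\Omega$ be a large field.
\begin{enumerate}
\item Every finite split embedding problem over $\Omega(x)$ has a regular solution.
\item Every finite split embedding problem $(L/\Omega,A)$ has a regular solution over $\Omega$ with a place above $x=\infty$ that is unramified over $\Omega(x)$, has residue field $L$, and has decomposition group $Q\subseteq A\rtimes Q$.
\end{enumerate}
\end{fact}

We also recall from \cite{Pop} that $K((s))$ is large for every field $K$, and that algebraic extensions of large fields are large.

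\section{Extensions that add no points}\label{sec:small}

In characteristic zero the following is due to Fehm \cite{Fe}.
We need Anscombe's version, since our fields may be imperfect.

\begin{fact}[{\cite[Theorem 1]{A}}]\label{fact:Anscombe}
Let $M$ be a large field of characteristic exponent $p$, and let $Y$ be an infinite subset of $M$ that is existentially definable with parameters.
Then there is $n$ such that the subfield generated by $Y$ contains $a^{p^n}$ for all $a\in M$.
\end{fact}

\begin{lemma}\label{lem:test}
Let $M/M_0$ be a field extension that is not algebraic.
If there is a smooth curve $C$ over $M_0$ with $C(M)=C(M_0)\neq\emptyset$, then $M$ is not large.
\end{lemma}
\begin{proof}
We may assume that $C$ is affine.
Suppose that $M$ is large.
Then the coordinates of the points of $C(M)$ form an infinite existentially definable set, and this set is contained in $M_0$.
By Fact~\ref{fact:Anscombe}, $M$ is algebraic over $M_0$, a contradiction.
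\end{proof}

Our task is thus to solve embedding problems without adding points to a curve.
We first show that any embedding problem can be solved over a field which, geometrically, comes from the prime field.

\begin{proposition}\label{prp:isotrivial}
Let $K$ be a field with prime field $k_0$, and let $(L/K,A)$ be a finite split embedding problem.
There are finitely generated regular extensions $F/K$ and $F_0/k_0$ such that the problem has a regular solution over $F$, and
\[
\overline{K}F\cong\Frac(\overline{K}\otimes_{k_0}F_0)\quad\text{over }\overline{K}.
\]
\end{proposition}
\begin{proof}
As in Noether's construction of generic extensions, let $Q=\Gal(L/K)$ act on $R=k_0(y_\sigma\mid\sigma\in Q)$ by the regular representation.
The field $R^Q((s))$ is large and is regular over $R^Q$.
By Fact~\ref{fact:Pop}, the problem $(R/R^Q,A)$ has a regular solution over it.
Hence this problem has a regular solution $N$ over a subfield $F_1\subseteq R^Q((s))$ that is finitely generated over $R^Q$.
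Put $F_0=RF_1$.
Then $F_0/F_1$ is Galois with group $Q$.
Moreover $F_0$ is regular over $R$, and so over $k_0$.

Let $Q$ act diagonally on $\Phi=\Frac(L\otimes_{k_0}F_0)$, and put $F=\Phi^Q$.
This field contains $K$ and $F_1$.
Since $Q$ acts faithfully on both $L$ and $F_0$, Galois theory gives equivariant isomorphisms
\[
L\otimes_K F\;\cong\;\Phi\;\cong\;F_0\otimes_{F_1}F.
\]
From the first, $\overline{K}\otimes_K F\cong\overline{K}\otimes_L\Phi\cong\Frac(\overline{K}\otimes_{k_0}F_0)$.
In particular $F/K$ is regular.
From the second, $N\otimes_{F_1}F\cong N\otimes_{F_0}\Phi$.
As $N/F_0$ is regular, this ring is a domain whose fraction field $N'$ is regular over $\Phi=LF$.
The extension $N'/F(x)$ is Galois with group $A\rtimes Q$, and the quotient $Q$ acts on $L$ in the given way.
So $N'$ is a regular solution over $F$.
\end{proof}

\begin{lemma}\label{lem:isotrivial}
Let $F/K$ be as in Proposition~\ref{prp:isotrivial}, let $M/K$ be finite, and let $C$ be a smooth projective curve over $M$.
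Suppose that $C$ has a nonconstant map to an elliptic curve $E$ whose $j$-invariant is transcendental over $k_0$.
Then $C(MF)=C(M)$.
\end{lemma}
\begin{proof}
Let $W$ be a variety over $\overline{k}_0$ with function field $\overline{k}_0F_0$.
Since $M$ is relatively algebraically closed in $MF$, a point of $C(MF)\setminus C(M)$ would give a nonconstant rational map from $W_{\overline{K}}$ to $C$, and so to $E$.
The set $W(\overline{k}_0)$ is dense in $W_{\overline{K}}$, so two of its points have distinct images in $E$.
Join them by an irreducible curve defined over $\overline{k}_0$.
Then $E$ is a quotient of $J_{\overline{K}}$, where $J$ is the Jacobian of the smooth projective model of this curve.
Thus $E$ is isogenous to an abelian subvariety of $J_{\overline{K}}$.
By Chow's theorem, that subvariety is defined over $\overline{k}_0$.
An elliptic curve isogenous to one defined over $\overline{k}_0$ has $j$-invariant in $\overline{k}_0$, so we have a contradiction.
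\end{proof}

The second kind of extension will make our field weakly large.

\begin{lemma}\label{lem:Weil}
Let $X$ be a smooth affine curve over $K$, let $L/K$ be a separable quadratic extension, and let $R=\Res_{L/K}X_L$ be the Weil restriction.
Let $M$ be any extension of $K$, and let $C$ be a smooth projective curve over $M$ with $g(C)\geq2$.
Suppose that $g(X)<g(C)$, or that $L\otimes_K M$ is a field.
Then $C(M(R))=C(M)$.
\end{lemma}
\begin{proof}
Otherwise there is a nonconstant rational map $f$ from $R_M$ to $C$.
Over $\overline{M}$ we have $R\cong X\times X$.
Let $X'$ be the smooth projective model of $X_{\overline{M}}$, and embed $C$ in its Jacobian.
Then $f$ extends to $X'\times X'$ and has the form $f(a,b)=f_1(a)+f_2(b)$.
If $f_1$ and $f_2$ were both nonconstant, we would have $C=f_1(X')+f_2(b)$ for every $b$.
The curve $C$ would then be stable under infinitely many translations, which is impossible as $g(C)\geq2$.
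So $f$ factors through one of the two projections.

It follows that $g(X)\geq g(C)$, and so $L\otimes_K M$ is a field.
Hence some automorphism of $\overline{M}/M$ is nontrivial on $L$.
It fixes $f$ and exchanges the two projections.
Therefore $f$ factors through both projections and is constant, a contradiction.
\end{proof}

\section{Projectively large fields}\label{sec:projective}

Over an imperfect field, a smooth curve need not have a smooth projective model.
So the following notion may be weaker than largeness, and we will see that it is.

\begin{definition}
A field $K$ is {\bf projectively large} if $X(K)$ is empty or infinite for each smooth projective curve $X$ over $K$.
\end{definition}

Such a field is infinite, as one sees from $X=\mathbb{P}^1$.
We use Bertini's theorem in the following form.

\begin{fact}[{cf.\ \cite{AK}}]\label{fact:Bertini}
Let $V$ be a smooth projective variety of dimension at least $2$ over an infinite field $K$, and let $P\in V(K)$.
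For all sufficiently large $d$, there is a hypersurface section of $V$ of degree $d$, defined over $K$, which contains $P$ and is a smooth variety.
\end{fact}

\begin{proposition}\label{prp:projective}
Let $K$ be a projectively large field of characteristic $p>0$.
\begin{enumerate}
\item Every finite split embedding problem over $K(x)$ has a regular solution.
\item If $[K^{1/p}:K]$ is finite, then $K$ is weakly large.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) We first show that $K^{\perf}$ is large.
Let $X$ be a smooth curve over $K^{\perf}$ with a rational point.
Its projective model is smooth, since $K^{\perf}$ is perfect.
This model and the point descend to a smooth projective curve with a rational point over $K^{1/q}$, for some power $q$ of $p$.
The field $K^{1/q}$ is isomorphic to $K$, so it is projectively large.
Hence $X(K^{\perf})$ is infinite.

Now let $(L/K(x),A)$ be a finite split embedding problem.
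The extension $K^{\perf}(x)/K(x)$ is purely inseparable.
So $N\mapsto NK^{\perf}$ is a bijection between the finite separable extensions of $K(x)$ and those of $K^{\perf}(x)$, and it preserves Galois groups.
By Fact~\ref{fact:Pop}(1), our problem has a solution $N$ such that $NK^{\perf}$ is a regular solution over $K^{\perf}(x)$.
An element of $N$ that is algebraic over $K$ then lies in $LK^{\perf}$ and is separable over $K(x)$, so it lies in $L$.
Thus $N$ is regular.

(2) Every finite separable extension $K'$ of $K$ is projectively large.
Indeed, let $X$ be a smooth projective curve over $K'$ with a rational point.
Then $\Res_{K'/K}X$ is a smooth projective variety with a $K$-point.
By repeated use of Fact~\ref{fact:Bertini}, it contains a smooth projective curve through that point.
So $X(K')=(\Res_{K'/K}X)(K)$ is infinite.

Let $X$ be any curve over $K$.
The smooth projective model of $X_{\overline{K}}$, together with one of its points and its birational map to $X$, is defined over $(K')^{1/q}$ for some finite separable $K'/K$ and some power $q$ of $p$.
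This field is finite over $K$ and isomorphic to $K'$.
So $X$ has infinitely many points in it.
\end{proof}

\section{Bounded ramification}\label{sec:ramification}

In this section $k=\overline{\mathbb{F}}_p$, and places are trivial on $k$.
A separable algebraic extension of $k(t)$ has {\bf ramification at most $e$} if, in each finite subextension, all ramification indices over $k(t)$ are at most $e$.
The curve in the next proof is one of the classical forms of the affine line; see \cite{Ru}.

\begin{lemma}\label{lem:not.large}
Let $K/k(t)$ be a separable algebraic extension with ramification at most $e$.
Then no finite extension of $K$ is large.
\end{lemma}
\begin{proof}
We begin with $K$ itself.
Let $q>e+1$ be a power of $p$, and consider the plane curve
\[
u=z^q+tu^q.
\]
It is smooth, it becomes isomorphic to the affine line over $k(t^{1/q})$, and it contains $(0,0)$.
We claim that it has no other $K$-point.
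Suppose that $(u,z)$ is a point with $u\neq0$ in a finite subextension $F$.
Let $w$ be a place of $F$, viewed as a valuation onto $\mathbb{Z}$, and let $e_w$ be its ramification index.
If $w(t)\geq0$, choose $a\in k$ with $w(t-a^q)=e_w$.
If $w(t)<0$, put $a=0$, so that $w(t-a^q)=-e_w$.
In both cases
\[
u=(z+au)^q+(t-a^q)u^q.
\]
The value of the second summand is not divisible by $q$, so the two summands have different values.
Therefore $w(u)\leq w(t-a^q)+qw(u)$, that is,
\[
(q-1)w(u)\geq-w(t-a^q).
\]
As $e_w<q-1$, this gives $w(u)\geq0$ for every $w$, and $w(u)>0$ when $w(t)<0$.
A nonzero element of $F$ cannot have a zero but no pole.
This proves the claim, so $K$ is not large.

Let $M/K$ be finite, and let $K'/K$ be its maximal separable subextension.
Then $K'$ has ramification at most $e[K':K]$, so it is not large.
We have $M\subseteq(K')^{1/p^n}$ for some $n$, and the latter field is isomorphic to $K'$.
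Since largeness passes to algebraic extensions, $M$ is not large.
\end{proof}

On a smooth projective curve, by contrast, we can find many points with small ramification.
At finitely many places we use the following consequence of a theorem of Moret-Bailly.

\begin{fact}[{\cite[Th\'eor\`eme 1.3]{MB}}]\label{fact:MB}
Let $X$ be a smooth curve over a global field $F_0$, and let $S_0$ be a finite set of places of $F_0$.
Suppose that $X$ has a point in the completion at each place of $S_0$.
Then $X$ has infinitely many closed points whose residue fields are separable over $F_0$ and totally split at all places of $S_0$.
\end{fact}

\begin{proposition}\label{prp:step}
Let $F/k(t)$ be finite and separable, and let $X$ be a smooth projective curve over $F$ with $X(F)\neq\emptyset$.
Let $S$ be a finite set of places of $F$, and let $\Sigma$ be a finite set of closed points of $X$.
Then there is a closed point $P\notin\Sigma$ such that $F(P)/F$ is separable, is unramified above $S$, and has all ramification indices at most $2$.
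\end{proposition}
\begin{proof}
Let $B$ be the smooth projective curve over $k$ with function field $F$, and put $g=g(X)$.
After enlarging $S$, we may assume that $S\neq\emptyset$ and that $X$ extends to a smooth projective family of curves $\pi:\mathcal{X}\to U$, where $U=B\setminus S$.

All our data descend to a global subfield of $F$.
By Fact~\ref{fact:MB}, there is an effective divisor $D$ on $X$ of degree $d\geq2g+2$, disjoint from $\Sigma$, which is a sum of $d$ distinct rational points over the completion $F_v$, for each $v\in S$.
Let $H=H^0(X,\mathcal{O}(D))$, and let $s_0\in H$ be a section with divisor $D$.
For $v\in S$, apply the implicit function theorem in $F_v$ at each of the $d$ simple zeros of $s_0$.
We obtain a lattice $\Lambda_v\subseteq H\otimes_F F_v$ such that
\begin{itemize}
\item[$(*)$] the divisor of each $s\in s_0+\Lambda_v$ is a sum of $d$ distinct $F_v$-points, none of which lies above $\Sigma$.
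\end{itemize}

Let $\mathcal{L}$ be the line bundle on $\mathcal{X}$ defined by the closure of $D$.
Then $s_0$ is a global section of $\mathcal{L}$.
Since $d>2g-2$, the sheaf $\pi_*\mathcal{L}$ is locally free, and its fibre at $b\in U$ is $H^0(\mathcal{X}_b,\mathcal{L}_b)$.
Extend it to a vector bundle $\mathcal{E}$ on $B$ whose completed stalk at each $v\in S$ is $\Lambda_v$.
Fix $b_0\in U$, and choose $m\geq0$ such that $\mathcal{E}(mb_0)$ is generated by its global sections.
Consider the affine space
\[
\mathcal{A}=s_0+H^0(B,\mathcal{E}(mb_0))\subseteq H
\]
over $k$.
Each $s\in\mathcal{A}$ satisfies $(*)$ at all $v\in S$, and is a section of $\mathcal{L}'=\mathcal{L}\otimes\pi^*\mathcal{O}_U(mb_0)$.

Let $y\in\mathcal{X}(k)$ lie above $b\in U$.
Restriction $\mathcal{A}\to H^0(\mathcal{X}_b,\mathcal{L}'_b)$ is surjective, by the choice of $m$.
As $d-3>2g-2$, vanishing to order at least $3$ at $y$ imposes three independent conditions on $H^0(\mathcal{X}_b,\mathcal{L}'_b)$.
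So the closed set of pairs $(s,y)\in\mathcal{A}\times\mathcal{X}$ for which $s|_{\mathcal{X}_{\pi(y)}}$ vanishes to order at least $3$ at $y$ has dimension at most
\[
\dim\mathcal{X}+\dim\mathcal{A}-3=\dim\mathcal{A}-1.
\]
Choose $s\in\mathcal{A}$ outside its projection.
The divisor $\mathcal{D}\subseteq\mathcal{X}$ of $s$ contains no fibre, so it is finite and flat over $U$, and it meets every fibre with multiplicities at most $2$.

Let $P$ be a point of the generic fibre of $\mathcal{D}$.
By $(*)$, we have $P\notin\Sigma$, and $F(P)/F$ is separable and totally split at $S$.
Let $w$ be a place of $F(P)$ above $b\in U$, with centre $y\in\mathcal{D}$.
The completed local ring of $\mathcal{D}$ at $y$ is free of rank at most $2$ over that of $U$ at $b$.
Hence $[F(P)_w:F_b]\leq2$, as required.
\end{proof}

\section{Hurwitz spaces}\label{sec:Hurwitz}

In this section all fields have characteristic zero, and $A$ is a nontrivial finite group.
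We replace the field $F$ of Proposition~\ref{prp:isotrivial} by the function field of a variety with trivial Albanese.

A {\bf pointed $A$-cover} over a field $F$ is a smooth projective curve $Z$ over $F$, with a map to $\mathbb{P}^1$ that is Galois with group identified with $A$ and unramified above $\infty$, together with a point of $Z(F)$ above $\infty$.
Pointed covers have no nontrivial automorphisms.
Let $\Conf_r$ be the space of unordered $r$-tuples of distinct points in the affine line.

\begin{fact}[{cf.\ \cite{RW}, \cite{LL}}]\label{fact:Hurwitz}
Pointed $A$-covers with exactly $r$ geometric branch points have a fine moduli space $H_r$ over $\mathbb{Q}$, which is finite \'etale over $\Conf_r$.
The covering $H_r(\mathbb{C})\to\Conf_r(\mathbb{C})$ is given by the action of the braid group on the $r$-tuples of nontrivial elements of $A$ that generate $A$ and have product $1$.
\end{fact}

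Let $Y$ be a connected component of $H_r(\mathbb{C})$.
The conjugacy classes $c_1,\dots,c_u$ of $A$ that occur in its tuples, and their multiplicities $n_1,\dots,n_u$, depend only on $Y$.
Colouring the branch points by their classes gives a finite \'etale map from $Y$ to the space $\Conf_{n_1,\dots,n_u}$ of configurations with $n_i$ points of the $i$-th colour.
We need one case of the computation of stable homology by Landesman and Levy.

\begin{fact}[{\cite[Section 1.4]{LL}}]\label{fact:LL}
There is an integer $N$, depending only on $A$, such that if $n_1,\dots,n_u\geq N$, then the map $H^1(\Conf_{n_1,\dots,n_u}(\mathbb{C}),\mathbb{Q})\to H^1(Y,\mathbb{Q})$ is an isomorphism.
\end{fact}

\begin{lemma}\label{lem:Albanese}
If $n_1,\dots,n_u\geq N$, then $Y$ has trivial Albanese.
\end{lemma}
\begin{proof}
The first rational cohomology of $\Conf_{n_1,\dots,n_u}$ embeds in that of the ordered configuration space.
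The latter is the complement of a hyperplane arrangement, so its $H^1$ is pure of weight $2$.
By Fact~\ref{fact:LL}, the mixed Hodge structure $H^1(Y,\mathbb{Q})$ is also pure of weight $2$.
If $Y'$ is a smooth projective compactification of $Y$, then $H^1(Y',\mathbb{Q})$ is the weight one part of $H^1(Y,\mathbb{Q})$, by \cite[Section 3.2]{De}.
So $H^1(Y',\mathbb{Q})=0$, and the Albanese variety of $Y'$ is zero.
\end{proof}

\begin{proposition}\label{prp:Hurwitz}
Let $(L/K,A)$ be a finite split embedding problem.
There is a smooth variety $V$ over $K$ with trivial Albanese such that, for every regular extension $F/K$ with $V(F)\neq\emptyset$, the problem has a regular solution over $F$.
\end{proposition}
\begin{proof}
The group $\Aut(A)$ acts on $H_r$ by changing the identification of the Galois group with $A$.
Let $H_r'$ be the form of $(H_r)_K$ obtained by twisting along $Q=\Gal(L/K)\to\Aut(A)$.
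Thus, for $F/K$ regular, a point of $H_r'(F)$ is a pointed $A$-cover $Z$ over $LF$ with the following property: each $\sigma\in Q$ lifts to a $\sigma$-semilinear automorphism of $Z$ which fixes the coordinate $x$ and the marked point, and which acts on $A$ by conjugation as $\sigma$ does.
These lifts are unique, so they define an action of $Q$.
The function field of $Z$ is therefore Galois over $F(x)$ with group $A\rtimes Q$, and is a regular solution over $F$.
Conversely, a regular solution with a place as in Fact~\ref{fact:Pop}(2) gives a point of $H_r'(F)$, for some $r$.

Apply this to $\Omega=K((s))$, to obtain $Z\in H_r'(\Omega)$.
Choose $b\in K$ that is not a branch point of $Z$, and pull $Z$ back along $x\mapsto x^N+b$.
This map is totally ramified above $\infty$, where $Z$ is unramified, so the pullback is geometrically connected.
It inherits the marked point and the action of $Q$.
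It has $N$ branch points above each branch point of $Z$, all with the same inertia class as that point.
We obtain a point of $H'_{Nr}(\Omega)$.

Let $V$ be the connected component of $H'_{Nr}$ that contains this point.
It is smooth, and it has a point in a regular extension of $K$, so it is geometrically integral.
Over $\overline{K}$ it is the base change of a component of $(H_{Nr})_{\overline{\mathbb{Q}}}$.
In the corresponding complex component, every class that occurs does so at least $N$ times.
By Lemma~\ref{lem:Albanese}, $V$ has trivial Albanese.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $K_0=k(t)$, and let $E$ be an elliptic curve over $K_0$ with $j$-invariant $t$.
We construct a chain $K_0\subseteq K_1\subseteq\cdots$ of finitely generated regular extensions, and let $K$ be its union.
At stage $n$ we are given
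\begin{itemize}
\item a finite split embedding problem over $K_n$,
\item a finite extension $M_n$ of $K_n$,
\item a smooth affine curve $X_n$ over $K_n$, and
\item an index $j(n)\leq n$.
\end{itemize}
All the fields are countable.
So, by the usual bookkeeping, we may arrange that every problem, finite extension and smooth affine curve over any $K_m$ is given, after base change, at some later stage, and that $j$ takes each value infinitely often.

At stage $n$ we make three choices.
First, choose a separable quadratic extension $L_n/K_n$ that is not contained in $M_iK_n$ for any $i\leq n$.
This is possible because $K_n$ is Hilbertian.
Put $R_n=\Res_{L_n/K_n}(X_n)_{L_n}$.
Second, choose a smooth projective curve $C_n$ over $K_n$, with a rational point and a nonconstant map to $E$, such that
\[
g(C_n)>\max\{1,g(X_0),\dots,g(X_n)\}.
\]
Such curves are obtained by applying Fact~\ref{fact:Bertini} to $E\times\mathbb{P}^1$, with $d$ large.
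Third, let $F_n/K_n$ be the extension provided by Proposition~\ref{prp:isotrivial} for the given problem.
Then define
\[
K_{n+1}=F_n(R_{j(n)}).
\]

(1) Every finite split embedding problem over $K$ comes from the one given at some stage $n$.
That problem has a regular solution over $F_n$, and hence over the regular extension $K$ of $F_n$.

(2) Every curve over $K$ has a dense open subset of the form $(X_i)_K$.
Whenever $j(n)=i$, the generic point of $R_i$ gives a point of $X_i(L_iK_{n+1})$ that is not algebraic over $K_n$.
This happens for infinitely many $n$, so $X_i(L_iK)$ is infinite.

(3) Every finite extension of $K$ is of the form $M_nK$.
We claim that, for all $m\geq n$,
\[
C_n(M_nK_m)=C_n(M_nF_m)=C_n(M_nK_{m+1}).
\]
The first equality is Lemma~\ref{lem:isotrivial}.
For the second, put $i=j(m)$ and $M=M_nF_m$, so that $M_nK_{m+1}=M(R_i)$.
If $i\leq n$, then $g(X_i)<g(C_n)$.
If $i>n$, then $L_i$ is not contained in $M_nK_i$, and $M$ is regular over $M_nK_i$, so $L_i\otimes_{K_i}M$ is a field.
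In either case Lemma~\ref{lem:Weil} applies, and the claim follows.
Therefore $C_n(M_nK)=C_n(M_n)\neq\emptyset$.
Since $M_nK$ is not algebraic over $M_n$, Lemma~\ref{lem:test} shows that it is not large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:algebraic}]
Let $k=\overline{\mathbb{F}}_p$.
A separable algebraic extension $K$ of $k(t)$ satisfies $[K^{1/p}:K]=p$.
So, by Proposition~\ref{prp:projective} and Lemma~\ref{lem:not.large}, it suffices to find one that is projectively large and has ramification at most $2$.

Suppose that $F/k(t)$ is finite and separable with ramification at most $2$.
Apply Proposition~\ref{prp:step} to a smooth projective curve with a rational point over $F$, taking for $S$ the set of places of $F$ that are ramified over $k(t)$.
Then $F(P)/k(t)$ again has ramification at most $2$.

Now build a chain $k(t)=F_0\subseteq F_1\subseteq\cdots$ by such steps.
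Treat each smooth projective curve with a rational point over some $F_n$ infinitely often, and at each step let $\Sigma$ contain the points already obtained on that curve.
The union of the chain has the required properties.

Finally, let $p$ be odd, and let $K$ be the compositum in the statement.
Ramification of index $2$ is tame, so $K$ has ramification at most $2$ by Abhyankar's lemma.
A smooth projective curve with a rational point over $K$ descends, with its point, to a finite subextension $F$.
The step above gives infinitely many closed points $P$ for which $F(P)$ embeds in $K$ over $F$.
So $K$ is projectively large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:MW}]
An embedding problem with $A$ trivial is its own solution, so part (a) is immediate from Proposition~\ref{prp:Hurwitz}.

For (b), put $K_0=\mathbb{Q}$ and $K_{n+1}=K_n(V_n)$, where $V_n$ is the variety provided by Proposition~\ref{prp:Hurwitz} for a problem over $K_n$ with $A$ nontrivial.
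Arrange that every such problem over every $K_m$ is eventually treated.
Then $K=\bigcup_nK_n$ has the D\`ebes--Deschamps property.

Let $M/K$ be finite, and let $Y$ be an abelian variety or a smooth projective curve of genus at least $2$ over $M$.
For some $n$, we have $M=M_nK$ with $M_n/K_n$ finite and $Y$ defined over $M_n$.
Over $\overline{M}$, the variety $Y$ embeds in an abelian variety.
So every rational map from $V_m$ to $Y$ is constant, and $Y(M_nK_{m+1})=Y(M_nK_m)$ for all $m\geq n$.
Hence $Y(M)=Y(M_n)$.
The field $M_n$ is finitely generated over $\mathbb{Q}$.
The conclusion now follows from the theorems of Mordell--Weil--N\'eron \cite[Chapter 6]{La} and of Faltings \cite{Fa} for finitely generated fields.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} A.~B. Altman and S.~L. Kleiman, {\em Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra 7 (1979), 775--790.

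\bibitem{A} S.~Anscombe, {\em Existentially generated subfields of large fields}, J. Algebra 517 (2019), 78--94.

\bibitem{BF} L.~Bary-Soroker and A.~Fehm, {\em Open problems in the theory of ample fields}, S\'emin. Congr. 27, Soc. Math. France, 2013; arXiv:1106.1310.

\bibitem{DD} P.~D\`ebes and B.~Deschamps, {\em The regular inverse Galois problem over large fields}, in: Geometric Galois Actions 2, Cambridge Univ. Press, 1997, 119--138.

\bibitem{De} P.~Deligne, {\em Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{Fa} G.~Faltings, {\em Complements to Mordell}, in: Rational Points (Bonn, 1983/1984), Vieweg, 1984, 203--227.

\bibitem{Fe} A.~Fehm, {\em Subfields of ample fields. Rational maps and definability}, J. Algebra 323 (2010), 1738--1744.

\bibitem{FJ} M.~D. Fried and M.~Jarden, {\em Field Arithmetic}, third edition, Springer, 2008.

\bibitem{HS} D.~Harbater and K.~F. Stevenson, {\em Local Galois theory in dimension two}, Adv. Math. 198 (2005), 623--653; second edition, arXiv:0907.3082.

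\bibitem{JY} W.~Johnson and J.~Ye, {\em Curve-excluding fields}, arXiv:2303.06063.

\bibitem{Ko} J.~Koenigsmann, {\em The regular inverse Galois problem over non-large fields}, J. Eur. Math. Soc. 6 (2004), 425--434.

\bibitem{LL} A.~Landesman and I.~Levy, {\em Homological stability for Hurwitz spaces and applications}, arXiv:2503.03861.

\bibitem{La} S.~Lang, {\em Fundamentals of Diophantine Geometry}, Springer, 1983.

\bibitem{MB} L.~Moret-Bailly, {\em Groupes de Picard et probl\`emes de Skolem II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 181--194.

\bibitem{Pop} F.~Pop, {\em Embedding problems over large fields}, Ann. of Math. 144 (1996), 1--34.

\bibitem{RW} M.~Romagny and S.~Wewers, {\em Hurwitz spaces}, S\'emin. Congr. 13, Soc. Math. France, 2006, 313--341.

\bibitem{Ru} P.~Russell, {\em Forms of the affine line and its additive group}, Pacific J. Math. 32 (1970), 527--539.

\bibitem{Sr} P.~Srinivasan, {\em A virtually ample field that is not ample}, Israel J. Math. 234 (2019), 769--776.

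\bibitem{Ye} J.~Ye, {\em The regular inverse Galois problem over fields avoiding a curve}, arXiv:2610.19689.

\end{thebibliography}
\end{document}
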